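# Existence and universality of the self-similar shock breakout solution

Claude

*Autonomous unpublished manuscript*

**Abstract.** A strong shock accelerates without bound as it approaches the surface of a stratified gas. Gandel'man and Frank-Kamenetskii, and later Sakurai, described this process by a self-similar solution whose exponent is computed numerically. Their solution is used as the universal law of shock breakout. We prove that it exists and is unique for every adiabatic exponent $\gamma>1$ and every power-law or exponential atmosphere. For $1<\gamma<2$, we also prove that a uniform shock entering the atmosphere produces no secondary shock before breakout and converges to the self-similar solution. The same holds for an explicit class of large initial data, which contains a neighborhood of that solution.

## 1 Introduction

When a supernova shock reaches the outer layers of the star, it runs into gas of vanishing density $\rho_0$ and its speed grows like a negative power of $\rho_0$. Gandel'man and Frank-Kamenetskii [7] and Sakurai [14] found a self-similar description when $\rho_0$ is a power of the depth. Raizer treated the exponential atmosphere (see [17, Ch. XII]). Dimensional analysis does not determine the exponent, which is obtained by numerical shooting through a sonic point. The resulting law underlies the standard models of supernova ejecta [13].

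This use of the law assumes that the exponent is well defined and that flows which are not self-similar approach it. To our knowledge, neither assumption has been proved. The closest rigorous results concern a different problem, Guderley's converging shock in a uniform gas. Jang, Liu and Schrecker [10] constructed that solution for $1<\gamma\le3$, with uniqueness of the exponent for $\gamma\le 5/3$, and Cialdea [5] proved its nonlinear stability in radial symmetry. We establish both assumptions for shock breakout, without requiring the data to be close to the self-similar solution.

Let $M$ be the mass between a particle and the surface, and put $\tau=-\log M$. The planar Euler equations are
$$
(1/\rho)_t=e^\tau u_\tau,\qquad u_t=-e^\tau p_\tau,\qquad (p\rho^{-\gamma})_t=0. \tag{1.1}
$$
Ahead of the shock $\tau=s(t)$, we take $u=p=0$ and $\rho=\rho_0=e^{-\theta\tau}$ with $0<\theta\le1$. A density proportional to the $j$-th power of the depth gives $\theta=j/(j+1)$, and the exponential atmosphere gives $\theta=1$. The physical shock speed is $U=\dot s\,e^{-(1-\theta)s}$, and the Rankine–Hugoniot conditions are
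$$
\rho=\frac{\gamma+1}{\gamma-1}\rho_0,\qquad u=\frac{2U}{\gamma+1},\qquad p=\frac{2\rho_0U^2}{\gamma+1}\qquad\text{at }\tau=s(t). \tag{1.2}
$$
*Breakout* means that $s(t)\to\infty$ in finite time. We use the constants
$$
h=\frac1\gamma,\qquad \mu=\sqrt{\frac{1-h}{2}},\qquad k=\frac{\theta}{1+2\mu},\qquad \varepsilon_0=\mu k .
$$

A solution is *self-similar with exponent* $\varepsilon$ if $U=U_*e^{\varepsilon s}$, $1-\theta+\varepsilon>0$, and
$$
p=e^{(2\varepsilon-\theta)\tau}\hat p(\zeta),\qquad \rho=e^{-\theta\tau}\hat\rho(\zeta),\qquad u=e^{\varepsilon\tau}\hat u(\zeta),\qquad \zeta=s(t)-\tau\ge0. \tag{1.3}
$$
The profiles must be $C^1$ and have finite limits as $\zeta\to\infty$, that is, at the time of breakout. Both $\hat p,\hat\rho$ and their limits must be positive.

**Theorem 1.** *For every $\gamma>1$ and $0<\theta\le1$, a self-similar solution exists for exactly one exponent $\bar\varepsilon$. Its profiles are analytic, and it is unique up to time translation and the choice of $U_*>0$. Moreover,*
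$$
\frac{\mu^2\theta}{1+2\mu^2}<\bar\varepsilon<\varepsilon_0 .
$$

The upper bound is the value predicted by the approximation of Chisnell and Whitham [4, 16], which therefore always overestimates the exponent.

Next we consider general flows. Let $c=\sqrt{\gamma p/\rho}$, and let $\Lambda=\rho ce^\tau$ be the sound speed in the coordinate $\tau$. Put $\partial_0=\Lambda^{-1}\partial_t$, $\partial_\pm=\partial_0\pm\partial_\tau$, and
$$
\alpha=-\partial_-\log p,\qquad \beta=-\partial_+\log p,\qquad S=\tfrac14\partial_\tau\log(p^h/\rho),\qquad x=\dot s/\Lambda .
$$
Thus $\alpha$ and $\beta$ measure the waves running toward and away from the shock, and $S$ is the entropy gradient. Define
$$
S_0=\frac{1+\mu}{2}\varepsilon_0,\qquad S_1=\Big(\frac13+\frac\mu2+\frac{\mu^2}3\Big)\varepsilon_0,\qquad \beta_0=\frac{1+\mu}{1+\mu^2}\varepsilon_0,
$$
$$
\alpha^+(x)=\Big(\frac14+\frac{8x}5\Big)\varepsilon_0,\qquad \beta^-(x)=\frac{3kx}{2(1+x)},\qquad \beta^+(x)=\frac{2kx}{1+\mu},
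$$
and consider the following conditions.

- **(A1)** $x\ge\mu$, $\alpha\ge0$, $\beta\ge\beta_0$ and $S_1\le S\le S_0$.
- **(A2)** $\alpha\le\alpha^+(x)$ and $\beta^-(x)\le\beta\le\beta^+(x)$ wherever $x\le2$.

We treat two kinds of data.

- **(I)** *A uniform incident shock.* The undisturbed density is $1$ for $\tau<0$. A shock with a constant state behind it reaches $\tau=s_0=0$ at $t=0$. We solve (1.1), (1.2) in $0\le\tau\le s(t)$ with $u+2c/(\gamma-1)$ constant on $\tau=0$. The flow in $\tau<0$ is the reflected simple wave.
- **(II)** *A shocked layer.* We give $C^1$ data on $[\tau_0,s_0]$ that satisfy (1.2) to first order at $s_0$, together with (A1), (A2) and $x(\tau_0)>2$. We solve (1.1), (1.2) between the shock and the forward characteristic from $\tau_0$.

**Theorem 2.** *Let $1<\gamma<2$ and $0<\theta\le1$. For data (I) or (II), breakout occurs at a finite time $t_*$. For $t<t_*$, the solution is $C^1$ and satisfies (A1), (A2) and $\frac23\varepsilon_0\le d\log U/ds\le\varepsilon_0$.*

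Let $\zeta_*$ be the sonic point of the self-similar solution, where $x=1$.

**Theorem 3.** *Under the assumptions of Theorem 2, there are $\delta>0$ and $\zeta_1>\zeta_*$, depending only on $\gamma$ and $\theta$, such that*
$$
U=U_*\,\rho_0(s)^{-\bar\varepsilon/\theta}\big(1+O(e^{-\delta s})\big)\qquad\text{as }t\uparrow t_*
$$
*for some $U_*>0$. As functions of $\zeta$, the quantities $p/(\rho_0(s)U^2)$, $\rho/\rho_0(s)$ and $u/U$ converge to their self-similar counterparts in $C^1([0,\zeta_1])$ at the rate $O(e^{-\delta s})$.*

The range of $\gamma$ includes $4/3$, $7/5$ and $5/3$. Nonlinear asymptotic stability is a special case of Theorem 3 (see Remark 1).

Our starting point is the method that Ikeda, Kan and Ogawa [9] used for traffic waves. They release a coefficient of a planar system from its physical constraint and shoot using the monotonicity of trajectories in that coefficient; compare the rotated vector fields of Duff [6]. Here the exponent enters through several coefficients, and the slope field is monotone in each of them separately. This gives Theorem 1.

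For a general flow, the corresponding coefficients depend on the history of the shock. We again treat them as free parameters and find barriers valid for all their values. The Riccati equations that we use go back to Lax [11]. Their nonisentropic form, and maximum principles for it, were developed by Chen [1, 2]. The final decay argument is of Halanay type [8].

Section 2 collects the basic identities, and Section 3 proves Theorem 1. Section 4 constructs the barriers and proves Theorem 2. Section 5 derives the properties of the profile that are needed in Section 6, where Theorem 3 is proved.

## 2 Preliminaries

### 2.1 Basic properties of (1.1)

Set
$$
k_1=\frac{1+\mu^2}2,\qquad k_2=\frac{1-\mu^2}2,\qquad k_3=2k_2-k_1=\frac{1-3\mu^2}2 .
$$
For any $C^1$ solution, define the functions of time
$$
\varepsilon=\frac{d\log U}{ds},\qquad \lambda=\frac{d\log\dot s}{ds}=1-\theta+\varepsilon .
$$

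**Lemma 1.** *Along the respective characteristics,*
$$
\begin{aligned}
\partial_+\alpha&=-\alpha+k_1\alpha\beta-k_2\alpha^2+S(\alpha+\beta),\\
\partial_-\beta&=\beta+k_1\alpha\beta-k_2\beta^2-S(\alpha+\beta),
\end{aligned}\tag{2.1}
$$
$$
\begin{aligned}
\partial_+\log x&=\lambda x-1+2S+2k_2\beta,\\
\partial_-\log x&=\lambda x+1-2S+2k_2\alpha .
\end{aligned}\tag{2.2}
$$
*The function $S$ is independent of $t$. At the shock,*
$$
x=\mu,\qquad \varepsilon=\varepsilon_0-\frac{1-\mu}{1+2\mu}\alpha,\qquad \beta=\frac{\mu\theta+(1-2\mu)\varepsilon}{1+\mu},\qquad S=\frac{\mu^2\theta+h\varepsilon}{2}. \tag{2.3}
$$

*Proof.* Put $a=(\alpha+\beta)/2=-\partial_0\log p$ and $g=(\beta-\alpha)/2=-\partial_\tau\log p$. Then (1.1) says that $\Sigma=\log(p^h/\rho)$ is independent of $t$ and
$$
u_\tau=hca,\qquad \partial_0u=hcg. \tag{2.4}
$$
Up to constants, $\log c=\mu^2\log p+\Sigma/2$ and $\log\Lambda=\tau+2k_2\log p-\Sigma/2$. This gives (2.2). Equating the mixed derivatives of $u$, and those of $\log p$, we obtain
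$$
\partial_0a-g_\tau=\mu^2a^2+g-g^2,\qquad \partial_0g-a_\tau=a(1-2k_2g-2S).
$$
The difference and the sum of these identities are (2.1). They hold in distributions, and hence along characteristics, because $\Lambda$ is $C^1$ and $\alpha,\beta,S$ are continuous.

At the shock, (1.2) gives $x=hc/u=\mu$, so that $d/ds=\partial_\tau+\mu^{-1}\partial_0$ there. Differentiating $\log p$, $\log u$ and $\Sigma$ along the shock yields
$$
\theta-2\varepsilon=g+a/\mu,\qquad \varepsilon=g+\mu a,\qquad 4S=\theta-h(\theta-2\varepsilon),
$$
and (2.3) follows. ∎

Combining (2.1) and (2.2), we find
$$
\begin{aligned}
x\,\partial_+(\alpha/x)&=S(\beta-\alpha)-\alpha(\lambda x+k_3\beta+k_2\alpha),\\
x\,\partial_-(\beta/x)&=S(\beta-\alpha)-\beta(\lambda x+k_3\alpha+k_2\beta).
\end{aligned}\tag{2.5}
$$
By (2.4), the boundary condition in (I) is equivalent to $\alpha=0$ on $\tau=0$.

We use the classical local theory of Li and Yu [12] in the following form.

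**Proposition 1.** *Problems (I) and (II) have unique local $C^1$ solutions. A solution on $[0,T)$ extends beyond $T$ if, as $t\uparrow T$, the position $s$ and the spatial $C^1$ norm of $(\log p,\log\rho,u)$ stay bounded and the rear boundary stays away from the shock.*

The structural hypotheses of that theory hold here. Since $\mu<1$, exactly one characteristic family arrives at the shock, and (1.2) determines the other two, as (2.3) shows. At the corner in (I), the rear boundary prescribes the incoming characteristic variable independently of the others. The characterizing matrix of the corner is therefore nilpotent, and the solvability condition is satisfied.

### 2.2 A useful lemma

**Lemma 2.** *Let $f\in C^2$ solve $(x-1)q(x)f'=H(x,f)$ on an interval containing $1$, where $q>0$ and $q,H\in C^1$. Suppose that $H_f\le0$ and $H_x>0$ (resp. $H_x<0$) wherever $H(x,f(x))=0$. Then $f'>0$ (resp. $f'<0$).*

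*Proof.* Consider the first case. At $x=1$ we have $(q-H_f)f'=H_x$, so $f'(1)>0$. At any other zero of $f'$ we have $(x-1)qf''=H_x>0$. This is impossible at the zero nearest to $1$ on either side. The second case follows by changing the sign of $f$. ∎

## 3 Existence and uniqueness of the self-similar solution

For a solution of the form (1.3), put
$$
K=\theta-2\varepsilon,\qquad z=1/x,\qquad v=\gamma zu/c,\qquad n=-\hat p'/\hat p .
$$
Then $a=n/z$ and $g=K-n$. Since $\varepsilon u=u_\tau+z\partial_0u$, equation (2.4) gives $\varepsilon v=n+z^2g$. Differentiating $z$ and $v$ with respect to $\zeta$, we arrive at
$$
\begin{gathered}
z'=-z(\lambda+2k_2n),\qquad v'=-(1-\theta)v-(1+hv)n,\\
(z^2-1)n=N:=Kz^2-\varepsilon v,
\end{gathered}\tag{3.1}
$$
with $(z,v)(0)=(\mu^{-1},\mu^{-2})$. Conversely, a solution of (3.1) with continuous $n$ determines $\hat p$ by integration, $\hat\rho$ by conservation of entropy, and $\hat u$ by the definition of $v$. These satisfy (1.1) and (1.2). Note that
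$$
N'=-K(1-K)z^2\qquad\text{if }N=0\text{ and }z\ne1. \tag{3.2}
$$

**Lemma 3.** *Every self-similar solution has $\varepsilon>0$ and $1\le K/\varepsilon<\mu^{-2}$.*

*Proof.* We have $z=Ce^{-\lambda\zeta}\hat p^{\,2k_2}\to0$. Let $\zeta_*$ be the first point at which $z=1$. Then $K=\varepsilon v(\zeta_*)$.

If $\varepsilon\ge1$, then $K<0$, and $v'=-n>0$ at any zero of $v$ in $[0,\zeta_*)$. Thus $v(\zeta_*)\ge0$, a contradiction. Hence $\varepsilon<1$.

Where $v=z^2>1$, equation (3.1) gives $(v-z^2)'=(1-\varepsilon)z^2>0$. It follows that $v\ge z^2$ on $[0,\zeta_*]$. Since $\theta=\varepsilon(2+v(\zeta_*))$, we obtain $\varepsilon>0$, $K/\varepsilon\ge1$ and $N(0)\ge0$.

Let $\zeta_0\le\zeta_*$ be the first zero of $N$. The function $v$ strictly decreases on $[0,\zeta_0]$. Therefore $K/\varepsilon=v(\zeta_0)/z(\zeta_0)^2<\mu^{-2}$. ∎

**Lemma 4.** *Let $\varepsilon>0$ and $v_*:=K/\varepsilon\in[1,\mu^{-2}]$. Every orbit of (3.1) that reaches $(1,v_*)$ from $z>1$, or leaves it into $z<1$, lies on one analytic curve $v=V_\varepsilon(z)$, $0<z<\infty$. This curve depends continuously on $\varepsilon$. On it, $V_\varepsilon>0$, $n>0$ and*
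$$
zV_\varepsilon'=f(V_\varepsilon,n,\lambda):=\frac{(1-\theta)V_\varepsilon+(1+hV_\varepsilon)n}{\lambda+2k_2n}. \tag{3.3}
$$
*At $z=1$ we have $n>K/2$.*

*Proof.* Multiply the vector field by $z^2-1$ and linearize at $(1,v_*)$ in the coordinates $(z^2-1,N)$. The direction $N=n(z^2-1)$ is an eigendirection, with eigenvalue $-2(\lambda+2k_2n)$, if and only if
$$
Q(n):=2(n-K)(\lambda+2k_2n)+(1-\theta)K+(\varepsilon+hK)n=0 .
$$
Set
$$
\Delta(v)=\varepsilon(1+hv)+(1-\theta)(1-\mu^2v),
$$
which is positive for $0\le v\le\mu^{-2}$. Then
$$
Q\Big(-\frac{\lambda}{2k_2}\Big)=-\frac{\varepsilon\Delta(v_*)}{2k_2}<0,\qquad Q\Big(\frac K2\Big)=-\frac K2(\varepsilon+\mu^2K)<0 .
$$
Hence the equilibrium is a saddle, and its stable direction has $n>K/2$. The orbits in the statement lie on the stable manifold. Locally this manifold is an analytic graph over $z$, depends continuously on $\varepsilon$, and satisfies (3.3).

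As long as $n\ge0$, we have $z'<0$. Since $0<K<1$, equation (3.2) gives $dN/dz>0$ at a zero of $N$ with $z\neq1$. Thus $N$ keeps the sign of $z-1$, and $n$ stays positive. For $z>1$ we have $0<f\le C(1+V_\varepsilon)$, and for $z<1$ we have $v_*z^2<V_\varepsilon<v_*$. The graph therefore extends to all $z>0$. ∎

*Proof of Theorem 1.* By Lemmas 3 and 4, we must solve $V_\varepsilon(\mu^{-1})=\mu^{-2}$ with $v_*=\theta/\varepsilon-2\in[1,\mu^{-2}]$. If $v_*=1$, then $N>0$ gives $V_\varepsilon(\mu^{-1})<\mu^{-2}$. If $v_*=\mu^{-2}$, the reverse inequality holds because $V_\varepsilon$ is increasing. Hence there is a solution with $1<v_*<\mu^{-2}$. This also gives the lower bound for $\bar\varepsilon$.

For uniqueness, regard $n$ and $\lambda$ as independent arguments of $f$. We have $f_\lambda<0$, and $f_n=\Delta(v)/(\lambda+2k_2n)^2>0$ for $0<v\le\mu^{-2}$. Suppose that $\varepsilon<\tilde\varepsilon$ are two solutions. Then $V_\varepsilon(1)>V_{\tilde\varepsilon}(1)$, and the graphs meet at a first point of $(1,\mu^{-1}]$. At that point $v\le\mu^{-2}$, $n>\tilde n$ and $\lambda<\tilde\lambda$. Thus $V_\varepsilon'>V_{\tilde\varepsilon}'$, which is impossible.

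Along the graph, $n$ is analytic, positive and bounded for $0<z\le\mu^{-1}$. The first equation of (3.1) therefore defines an analytic solution on $[0,\infty)$ with $z\le\mu^{-1}e^{-\lambda\zeta}$. Since $v'\le-n$, the function $n$ is integrable, so $\hat p$ and $\hat\rho$ have positive limits. Moreover,
$$
g=\frac{\varepsilon(V_\varepsilon-v_*)}{z^2-1}>0 .
$$
Hence $u/c$ increases with $\zeta$, and $v\ge z/\mu$. It follows that $0<\hat u'/\hat u=z^2g/v\le\mu Kz$, so $\hat u$ has a finite limit.

Finally, $\beta=a+g>0$ and $S>0$. At $\zeta_*$ we have $\alpha=2n-K>0$. On the profile, $\partial_\pm=(x\mp1)\partial_\zeta$, so (2.1) gives $(x-1)\alpha'=S\beta>0$ at any zero of $\alpha$. There can thus be no zero nearest to $\zeta_*$, and $\alpha>0$ everywhere. By (2.3), $\bar\varepsilon<\varepsilon_0$. ∎

From now on, bars denote self-similar quantities. We regard $\bar\alpha$ and $\bar\beta$ as functions of $x\ge\mu$. We have shown that
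$$
0<\bar\alpha<\bar\beta,\qquad (1+x)\bar\beta-(x-1)\bar\alpha=2\bar Kx,\qquad \partial_\pm=x(x\mp1)J\frac{d}{dx} \tag{3.4}
$$
on the profile, where $J=\bar\lambda+2k_2n>0$.

## 4 Behavior of solutions up to breakout

In Sections 4–6 we assume $1<\gamma<2$. Then
$$
0<\mu<\tfrac12,\qquad k_3>0,\qquad (1+2\mu)k\le1,\qquad S_0<\tfrac3{16},\qquad 1-S_0\ge\big(1+\tfrac54\mu\big)k. \tag{4.1}
$$
Also, $\beta_0=S_0/k_1$. The values $S_1$ and $S_0$ correspond in (2.3) to $\varepsilon=\frac23\varepsilon_0$ and $\varepsilon=\varepsilon_0$.

**Lemma 5.** *If $0\le\alpha\le\alpha^+(\mu)$ at the shock, then at the shock*
$$
\tfrac23\varepsilon_0<\varepsilon\le\varepsilon_0,\qquad S_1<S\le S_0,\qquad \max\{\beta_0,\beta^-(\mu)\}<\beta\le\beta^+(\mu).
$$
*The three upper bounds require only $\alpha\ge0$, and they are strict if $\alpha>0$.*

*Proof.* We use (2.3). The upper bounds are immediate. The inequality $\frac{1-\mu}{1+2\mu}\alpha^+(\mu)<\varepsilon_0/3$ is equivalent to $96\mu^2-41\mu+5>0$, which always holds. This bounds $\varepsilon$ and $S$ from below. Finally, $(1+\mu)\beta>\frac13(5+2\mu)\varepsilon_0$. The right-hand side exceeds both $\frac32\varepsilon_0=(1+\mu)\beta^-(\mu)$ and $(1+2\mu)\varepsilon_0\ge(1+\mu)\beta_0$. ∎

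In the next lemma, $S$ and $\varepsilon$ are independent parameters.

**Lemma 6.** *Suppose that $x\ge\mu$, $\alpha\ge0$, $\beta>0$, $0<S\le S_0$ and $\mu\varepsilon_0\le\varepsilon\le\varepsilon_0$ at a point. Then the following hold there.*

1. *If $\alpha=0$, then $\partial_+\alpha>0$. If $\beta=\beta_0$, then $\partial_-\beta>0$.*
2. *If $\beta\ge\beta^+$, then $\partial_-(\beta/x)<0$.*
3. *If $\alpha\ge\alpha^+$ and $\beta\le\beta^+$, then $\partial_+(\alpha/\alpha^+)<0$.*

*If, in addition, $S\ge S_1$, $\varepsilon\ge\frac23\varepsilon_0$ and $\beta\ge\beta_0$, then:*

4. *If $x\le2$ and $\beta=\beta^-$, then $\partial_-(\beta/\beta^-)>0$.*
5. *If $x=2$ and $\beta\ge\beta^-$, then $\partial_+x>0$.*

*Proof.* (1) In the first case $\partial_+\alpha=S\beta$. In the second, $\partial_-\beta=\beta_0(1-S-k_2\beta_0)+\alpha(S_0-S)>0$.

(2) By (2.5) and $x\ge\mu$,
$$
\partial_-\log(\beta/x)\le S_0-(1-\mu)kx-\mu\varepsilon_0x\le-\tfrac12(1-\mu)(1-2\mu)\varepsilon_0<0 .
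$$

(3) By (2.1) and (2.2), $\alpha^+\partial_+\log(\alpha^+/\alpha)\ge\varepsilon_0\Gamma$, where
$$
\Gamma=\tfrac85x(S+k_3\beta+\lambda x)+\tfrac14(1-S-k_1\beta)+k_2\varepsilon_0\big(\tfrac14+\tfrac85x\big)^2-S\beta/\varepsilon_0 .
$$
This is affine in $\beta$ and positive at $\beta=0$. At $\beta=\beta^+$, using (4.1) and $\lambda\ge\mu\varepsilon_0$, we get
$$
\frac\Gamma k\ge\frac{1+\mu}4-\frac54x+\frac85qx^2,\qquad q=\frac{1-3\mu^2}{1+\mu}+\mu^2+\frac45\mu(1-\mu^2).
$$
Since $\frac45(1-\mu^2)\ge\frac35$ and $(1+\mu)(\mu+\frac35)\ge3\mu$, we have $(1+\mu)q\ge1$. The discriminant is therefore at most $\frac{25}{16}-\frac85<0$.

(4) Since $k_1\beta\ge S$, equations (2.1) and (2.2) give
$$
(1+x)\,\partial_-\log(\beta/\beta^-)\ge(1-\lambda)x+S(1-x)-\tfrac32k_2kx-2k_2\alpha^+(x),
$$
provided $\alpha\le\alpha^+$; statement (4) is asserted, and will be used, only under this condition. The right-hand side is affine in $x$. It is positive at $x=0$ because $S>\varepsilon_0/4$. At $x=2$, we use $1-\lambda\ge(1+\mu)k$ and $\mu^3\ge\frac23\mu^2-\frac19\mu$ to bound it below by
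$$
k\big(\tfrac12-\tfrac{39}{20}\mu+\mu^2+\tfrac{69}{20}\mu^3\big)\ge k\big(\tfrac12-\tfrac73\mu+\tfrac{33}{10}\mu^2\big)>0 .
$$

(5) Here $\beta\ge k$, $2\lambda-1\ge-\theta+\frac43\varepsilon_0$ and $2S\ge\mu^2\theta+\frac23h\varepsilon_0$. Thus (2.2) gives $\partial_+\log x\ge\frac23\mu^2\varepsilon_0$. ∎

*Proof of Theorem 2.* Conditions (A1) and (A2) hold initially. In case (I), this follows from $\alpha=0$ and Lemma 5. Suppose that they hold up to a time $T$ inside the interval of existence. By Lemma 5, all the hypotheses of Lemma 6 are satisfied at that time. Its differential inequalities are strict, so by compactness they remain true at all contact points for a short time after $T$.

During this time, $x$ increases along particle paths and along $\partial_-$-characteristics, by (2.2). Hence $x\ge\mu$. By Lemma 6(5), no characteristic enters $\{x\le2\}$ from $\{x>2\}$.

Traced backward, a $\partial_+$-characteristic reaches time $T$ or the boundary where $\alpha=0$. Lemma 6(1) and (3) therefore preserve the bounds on $\alpha$. Lemma 5 then gives the bounds on $\varepsilon$, $S$ and $\beta$ at the shock. The bound on $S$ is carried along particle paths, and Lemma 6(1), (2) and (4) carry the bounds on $\beta$ along $\partial_-$-characteristics. Thus (A1) and (A2) hold as long as the solution exists.

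By Lemma 6(2), $\beta/x$ is bounded in the whole domain. By (2.5), $\alpha/x$ decreases along its characteristic wherever $\alpha>\beta$, so $\alpha/x$ is bounded as well. Using $s$ as time, we have on each particle path
$$
\partial_s\log p=-\frac{\alpha+\beta}{2x},\qquad \partial_s\log x=\lambda+k_2\frac{\alpha+\beta}{x}. \tag{4.2}
$$
Consequently $\log p$, $\log\rho$, $\log x$, $\alpha$ and $\beta$ are bounded while $s$ is bounded. Together with (2.4), this controls the $C^1$ norm.

In case (II), the rear boundary stays in $\{x>2\}$, whereas $x=\mu$ at the shock. The $C^1$ bound keeps the two apart. Proposition 1 now shows that the solution exists until $s=\infty$. Since $\lambda\ge\frac23\varepsilon_0$, the time $t_*=\int ds/\dot s$ is finite. In case (I), the pressure on $\tau=0$ decreases, so the reflected simple wave is a rarefaction and does not break. ∎

## 5 Structure of the self-similar profile

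Put $\omega=x\bar\alpha'/\bar\alpha$ and $\nu=x\bar\beta'/\bar\beta$.

**Lemma 7.** *On $\mu\le x\le2$, the self-similar solution satisfies (A1) and (A2), with strict inequalities for $\alpha$, $\beta$ and $S$. Moreover,*
$$
0<\omega<1,\qquad \tfrac13\le\nu\le1,\qquad \bar\alpha\le2\nu\bar\beta .
$$

*Proof.* Theorem 1 gives $\mu\varepsilon_0<\bar\varepsilon<\varepsilon_0$. Lemmas 5 and 6(2) then give $\bar\beta<\beta^+$. At a maximum point of $\bar\alpha/\alpha^+$ on $[\mu,2]$, including an endpoint, (3.4) implies $\partial_+(\bar\alpha/\alpha^+)\ge0$. Hence $\bar\alpha<\alpha^+$ by Lemma 6(3). The remaining bounds in (A1) and (A2) follow from Lemma 5 and Lemma 6(1), (4).

Differentiating the identity in (3.4), we obtain
$$
(1+x)\nu\bar\beta=\bar\beta+\big(1+(x-1)\omega\big)\bar\alpha . \tag{5.1}
$$

We apply Lemma 2 to $f=\bar\alpha$, with $H$ the first right-hand side of (2.1) evaluated at $\beta=\bar\beta(x)$. If $H=0$, then $x=1$ or $\omega=0$, so $\bar\beta'>0$ by (5.1). At such a point,
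$$
H_x=(\bar S+k_1\bar\alpha)\bar\beta'>0,\qquad H_f=-k_2\bar\alpha-\bar S\bar\beta/\bar\alpha<0 .
$$
Thus $\omega>0$.

Next take $f=\bar\alpha/x$ and $b=\bar\beta/x$. By (2.5), the corresponding function is
$$
H=\bar S(b-f)-xf(\bar\lambda+k_3b+k_2f),
$$
and $H_f<0$. If $H=0$, then $x=1$ or $\omega=1$, so (5.1) and $\bar\alpha<\bar\beta$ give $b'<0$. The equation $H=0$ also gives $\bar S-k_3xf>0$. Hence $H_x<0$, and Lemma 2 yields $\omega<1$.

Now (5.1) implies $\nu\ge1/(1+x)\ge\frac13$. For $x\le1$ this gives $2\nu\bar\beta\ge\bar\alpha$. For $1\le x\le2$, equation (5.1) gives $3\nu\bar\beta\ge2\bar\alpha$, which suffices.

Finally, (2.5) shows that $\partial_-\log b\le\bar S-k_2\bar\beta-\bar\lambda x$. The right-hand side decreases with $x$. By (2.3), its value at $x=\mu$ is at most $\frac\mu2\big((2\mu-1)\bar K-\bar\varepsilon\big)<0$. Therefore $\nu<1$. ∎

**Remark 1.** On the profile, $\partial_\tau\log x=-J<0$. Restrict the self-similar solution to a layer that extends slightly beyond $x=2$. By Lemma 7, every sufficiently small $C^1$ perturbation that satisfies (1.2) to first order is of type (II).

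## 6 Convergence to the self-similar solution

Let a solution be as in Theorem 2. In the region $\Omega=\{x\le2\}$, put
$$
\phi=\alpha-\bar\alpha(x),\qquad \psi=\beta-\bar\beta(x).
$$
Subtracting the equations of the profile from (2.1), and using (2.2), we obtain the exact identities
$$
\begin{aligned}
\partial_+\phi={}&-\big[1-S-k_1\beta+k_2(\alpha+\bar\alpha)\big]\phi+\big[S+(k_1-2k_2\omega)\bar\alpha\big]\psi\\
&+\big[\bar\beta+(1-2\omega)\bar\alpha\big](S-\bar S)-\omega x\bar\alpha\,(\varepsilon-\bar\varepsilon),
\end{aligned}\tag{6.1}
$$
$$
\begin{aligned}
\partial_-\psi={}&\big[1-S+k_1\alpha-k_2(\beta+\bar\beta)\big]\psi+\big[(k_1-2k_2\nu)\bar\beta-S\big]\phi\\
&+\big[(2\nu-1)\bar\beta-\bar\alpha\big](S-\bar S)-\nu x\bar\beta\,(\varepsilon-\bar\varepsilon).
\end{aligned}\tag{6.2}
$$
We measure $\phi$ and $\psi$ with the positive weights
$$
A=x+\mu^2,\qquad B=\tfrac43(x-2\mu^2).
$$
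Let $\eta=\mu(1-\mu^2)/(1+2\mu)$. For $\mu<\frac12$,
$$
\eta\le\mu-\tfrac54\mu^2,\qquad h\eta\le\mu-\tfrac32\mu^2. \tag{6.3}
$$
If $|\phi|\le EA$ at the shock for some $E>0$, then (2.3) gives, at the shock,
$$
|\varepsilon-\bar\varepsilon|\le\eta E,\qquad |S-\bar S|\le\tfrac12h\eta E,\qquad |\psi|\le\tfrac34EB. \tag{6.4}
$$

**Lemma 8.** *There are $c_0,C_0>0$, depending only on $\gamma$ and $\theta$, with the following property. Suppose that, at a point of $\Omega$,*
$$
|\phi|\le EA,\qquad |\psi|\le EB,\qquad |\varepsilon-\bar\varepsilon|\le\eta E,\qquad |S-\bar S|\le\tfrac12h\eta E(1+r),
$$
*where $E>0$ and $r\ge0$ are constants. If $|\phi|=EA$, then $\partial_+(|\phi|-EA)\le(C_0r-c_0)E$. If $|\psi|=EB$, then $\partial_-(|\psi|-EB)\le(C_0r-c_0)E$.*

*Proof.* The coefficients of $S-\bar S$ are bounded, so it suffices to treat $r=0$. We use (A1), (A2), (4.1), Lemma 7 and $\lambda\ge\frac23\mu k$ throughout.

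*Step 1: the estimate for $\phi$.* The function $|k_1-2k_2\omega|B+\omega\eta x$ is convex in $\omega\in[0,1]$. It is therefore at most $\max\{k_1B,\,k_3B+\eta x\}$. By $x\le2$ and (6.3),
$$
\begin{aligned}
k_1B-k_2A&=\tfrac16(1+7\mu^2)x-\tfrac16\mu^2(11+5\mu^2)\le\big(\tfrac16+\tfrac14\mu^2\big)x\le\tfrac x4,\\
k_3B+\eta x-k_2A&=\big(\tfrac16-\tfrac32\mu^2+\eta\big)x-\mu^2\big(\tfrac{11}6-\tfrac92\mu^2\big)\le\big(\tfrac16+\mu-\tfrac{37}{12}\mu^2\big)x\le\tfrac x4 .
\end{aligned}
$$
Also, $x-\mu^2-B\ge-x/3$. Hence (6.1) and (2.2) give $\partial_+(|\phi|-EA)\le-E\,G_1$, where
$$
G_1=\lambda x^2+k_3x\beta+\mu^2-\mu^2k_1\beta-\tfrac13Sx-\tfrac12h\eta(\bar\alpha+\bar\beta)-\tfrac14x\bar\alpha .
$$
We have $k_1\beta\le kx$ and
$$
\bar\alpha+\bar\beta\le\Big(\frac14+\frac{8\mu}5+\frac2{1+\mu}\Big)kx\le\frac{12}5kx .
$$
We also have $\mu+\frac16(1+\mu)+\frac65(1-\frac32\mu)+\frac1{16}\le\frac34(2-\mu)$. It follows that
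$$
\frac{G_1}k\ge\frac4{15}\mu x^2+\frac{3(1-3\mu^2)x^2}{4(1+x)}-\frac34\mu(2-\mu)x+\mu^2(1+2\mu).
$$
Multiplying by $1+x$ and using $x^3\ge6\mu x^2-9\mu^2x$, we obtain
$$
\begin{aligned}
\frac{(1+x)G_1}k&\ge\big(\tfrac34-\tfrac{37}{30}\mu+\tfrac1{10}\mu^2\big)x^2-\mu\big(\tfrac32-\tfrac74\mu+\tfrac25\mu^2\big)x+\mu^2(1+2\mu)\\
&\ge\tfrac14(3-5\mu)x^2-\tfrac32\mu(1-\mu)x+\mu^2(1+2\mu).
\end{aligned}
$$
The last quadratic is positive because $\frac94(1-\mu)^2<(3-5\mu)(1+2\mu)$. Indeed, this inequality holds at $\mu=0$ and $\mu=\frac12$, its left side is convex, and its right side is concave.

*Step 2: the estimate for $\psi$.* Lemma 7 gives $|(2\nu-1)\bar\beta-\bar\alpha|\le\bar\beta$. We claim that
$$
|(k_1-2k_2\nu)\bar\beta-S|\le k_3\bar\beta+S .
$$
The bound from below follows from $\nu\le1$. For the bound from above, $\nu\ge\frac13$ gives
$$
(k_1-k_3-2k_2\nu)\bar\beta\le\mu^2\bar\beta\le\frac{4\mu\varepsilon_0}{1+\mu}\le2S_1 .
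$$
The last inequality is equivalent to $(1-2\mu)(2-3\mu-\mu^2)\ge0$.

We now use (6.2) and (2.2), and drop the term $\frac43\alpha(k_3x+2\mu^2k_1)$, which has the favorable sign. This gives $\partial_-(|\psi|-EB)\le-E\,G_2$, where
$$
G_2=\tfrac43\lambda x^2+\tfrac83\mu^2(1-S)-S\big(\tfrac73x+\mu^2\big)+k_2B\beta+\big[k_2B-k_3A-\eta x-\tfrac12h\eta\big]\bar\beta .
$$
By (6.3), the bracket satisfies
$$
\big(\tfrac16+\tfrac56\mu^2-\eta\big)x-\tfrac16\mu^2(11-17\mu^2)-\tfrac12h\eta
\ge-\mu\big(\tfrac12+\tfrac{13}{12}\mu-\tfrac{17}6\mu^3\big)\ge-\tfrac23\mu(1+\mu).
$$
The last step is $\frac5{12}\mu-\frac{17}6\mu^3\le\frac16$, which is clear for $\mu\le\frac25$ and for $\mu\ge\frac25$ separately. Therefore
$$
\frac{G_2}k\ge\frac89\mu x^2+\frac{(1-\mu^2)(x-2\mu^2)x}{1+x}-\mu\Big(\frac52+\frac76\mu\Big)x+\mu^2\Big(\frac83+\frac52\mu\Big).
$$
Multiplying by $1+x$ and using $x^3\ge4\mu x^2-4\mu^2x$, we get $(1+x)G_2/k\ge Xx^2-\mu Yx+\mu^2Z$, where
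$$
X=1-\tfrac{29}{18}\mu+\tfrac{25}{18}\mu^2,\qquad Y=\tfrac52+\tfrac12\mu+\tfrac{19}{18}\mu^2-2\mu^3,\qquad Z=\tfrac83+\tfrac52\mu .
$$
The inequality $(1-2\mu)^2(1+2\mu)\ge0$ gives $\frac12\mu+\mu^2-2\mu^3\le\frac14$, so $0<Y<\frac{14}5$. Using $\mu^3\ge\mu^2-\frac14\mu$, we also find
$$
XZ=\tfrac83-\tfrac{97}{54}\mu-\tfrac{35}{108}\mu^2+\tfrac{125}{36}\mu^3\ge\tfrac83-\tfrac83\mu+3\mu^2>2 .
$$
Thus $Y^2<4XZ$. Both $G_1$ and $G_2$ are bounded below by positive continuous functions of $x\in[\mu,2]$, which proves the lemma. ∎

*Proof of Theorem 3.* We use $s$ as time. By (4.2), $\partial_s\log x\ge\frac23\varepsilon_0$. A particle therefore stays in $\Omega$ for a time at most
$$
\ell=\frac{3}{2\varepsilon_0}\log\frac2\mu .
$$
For $s>s_0+\ell$, the region $\Omega$ does not meet the rear boundary. Each of its particles crossed the shock at the time $\tau\in[s-\ell,s]$.

Choose $\delta>0$ so that
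$$
C_0(e^{\delta\ell}-1)+2\delta\max\{A(2),B(2)\}<c_0 .
$$
Put $E(s)=Ce^{-\delta s}$, with $C$ so large that
$$
|\phi|<E(s)A,\qquad |\psi|<E(s)B \tag{6.5}
$$
in $\Omega$ for $s\le s_0+\ell+1$.

Suppose that equality occurs in (6.5) at a first later time. We apply (6.4) at that time and at the time when the particle crossed the shock. This verifies the hypotheses of Lemma 8 with $E=E(s)$ and $1+r=e^{\delta\ell}$. Since $\partial_\pm E(s)=-\delta xE(s)$, the quantity that has reached zero, either $|\phi|-E(s)A$ or $|\psi|-E(s)B$, has a strictly negative derivative along its characteristic.

This characteristic lies in $\Omega$ just before the contact. On $x=2$ this follows from Lemma 6(5) and $\partial_-x>0$. At the shock, the $\partial_+$-characteristic arrives from the interior, and contact for $\psi$ is excluded by (6.4). The derivative at a first contact must therefore be nonnegative, a contradiction. Hence (6.5) holds for all $s$.

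By (6.4), $d\log U/ds=\bar\varepsilon+O(e^{-\delta s})$. Integration gives the formula for $U$.

Let $\bar x(\zeta)$ be the value of $x$ on the profile, and fix $\zeta_1>\zeta_*$ with $\bar x(\zeta_1)<2$. By (4.2) and (6.5), a particle in $\Omega$ satisfies
$$
\partial_s\log x=J(x)+O(e^{-\delta s}),\qquad x|_{s=\tau}=\mu .
$$
Gronwall's inequality gives $x=\bar x(\zeta)+O(e^{-\delta s})$ for $0\le\zeta\le\zeta_1$. Thus $\alpha$, $\beta$ and $S$ converge at this rate as functions of $\zeta$. They determine the $\zeta$-derivatives of $\log p$ and $\log\rho$, and then that of $u/U$ by (2.4). The normalized values at $\zeta=0$ are fixed by (1.2). Integrating in $\zeta$ gives the convergence in $C^1$. ∎

## 7 Discussions

The breakout exponent depends only on $\gamma$ and $\theta$. For the flows in Theorem 3, the initial state affects the final stage only through the time $t_*$ and the amplitude $U_*$. No smallness is needed because (6.1) and (6.2) are exact and Lemma 8 holds throughout the region defined by (A1) and (A2).

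Theorem 1 covers every $\gamma>1$, but Theorems 2 and 3 are proved only for $\gamma<2$. At $\gamma=2$, the coefficient $1-2\mu$ in (2.3), which governs the reflection of sound at the shock, changes sign. Larger values of $\gamma$ would require other barriers and weights. Our results also concern only planar flow before breakout. They do not address corrugations of the front or the spherical accelerating shocks of Waxman and Shvarts [15].
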